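\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\VolT}{\textsc{Vol3}}
\newcommand{\eps}{\epsilon}
\newcommand{\cover}{\widetilde}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title[Positive spun triangulations and large systole]{Hyperbolic manifolds with large systole have positive spun triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is a universal constant $L$ such that every closed oriented hyperbolic three-manifold with systole at least $L$ has a positive ideal triangulation spun about any one of its shortest geodesics.
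The dihedral angles are bounded away from zero, again universally.
So the failure of positivity that Futer, Purcell, and Schleimer found for the shortest geodesics of \VolT\ can occur only when the systole is bounded.
\end{abstract}

\maketitle

\section{Introduction}

Let $\gamma$ be a simple closed geodesic in a closed, connected, oriented hyperbolic three-manifold $N$.
Following~\cite{FPS}, a \emph{positive spun triangulation} of $(N,\gamma)$ consists of an ideal triangulation of $N-\gamma$ and a shape for each tetrahedron, such that
\begin{itemize}
\item every shape lies in the upper half-plane, and
\item the resulting hyperbolic metric has completion $N$.
\end{itemize}
The \emph{systole} of $N$ is the length of its shortest closed geodesics.
We prove the following.

\begin{theorem}\label{Thm:Main}
There are universal constants $L,\theta_0>0$ with this property.
Suppose that $N$ is a closed, connected, oriented hyperbolic three-manifold with systole at least $L$.
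Suppose that $\gamma$ is a shortest closed geodesic or, more generally, any simple closed geodesic with an embedded tube of radius $L/4$.
Then $(N,\gamma)$ admits a positive spun triangulation with all dihedral angles at least $\theta_0$.
The direction of spinning may be prescribed.
\end{theorem}

There is no hypothesis on the volume, homology, or symmetry of $N$.
In particular, the closed hyperbolic three-manifolds that have no positive spun triangulation all have systole less than one universal constant.
The theorem does not decide whether any such manifold exists; see Section~\ref{Sec:Further}.

\subsection{History and context}

Spun triangulations come from Thurston's theory of hyperbolic Dehn filling~\cite[Chapter~4]{Thurston}.
For a cusped manifold, Epstein and Penner~\cite{EP} give a decomposition into convex ideal polyhedra.
Whether there is always a positive ideal \emph{triangulation} was open for decades; see~\cite{PP, LST, HP} for the problem and for partial results.
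Ge~\cite{Ge} recently answered it affirmatively.
Since positivity is an open condition, his theorem gives positive spun triangulations for all sufficiently long fillings of any fixed cusped manifold.
These fillings have very short systoles.

The closed case is different in kind.
Choi~\cite{Choi} found an obstruction to positivity and applied it to a cone manifold.
Futer, Purcell, and Schleimer~\cite{FPS} used it to prove that $(\VolT,\gamma)$ has no positive spun triangulation when $\gamma$ is a shortest or second-shortest geodesic.
They conjecture the same for every simple closed geodesic in \VolT.
So the lower bound on the systole in Theorem~\ref{Thm:Main} cannot be removed.
Existence also matters in practice, since verified computations for closed manifolds take a positive spun triangulation as input~\cite{HIKMOT, GHHT}.

The difficulty is that the vertices of a spun triangulation are loxodromic fixed points.
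They carry no invariant horoballs, so the construction of Epstein and Penner is not available.

\subsection{Outline and sources}

One may try the Voronoi diagram of the lifts of $\gamma$.
Each of its vertices gives four lifts, and their forward endpoints span an ideal tetrahedron.
However, a nearly flat tetrahedron, or \emph{sliver}, may have the wrong orientation, and we have no control over how slivers are distributed.

Our remedy is to attach trees to $\gamma$ before taking the Voronoi diagram.
A quasiconvex tree containing a lift of $\gamma$ looks, from far away, like the forward endpoint of that lift.
We grow the trees at random until they come within a large distance $D$ of every point.
A sliver of the wrong orientation then occurs roughly once per edge of the trees.
Slivers with any additional degeneracy are exponentially rarer, and the Lov\'asz local lemma lets us avoid them altogether.
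The remaining slivers are isolated, and a small local change of weight removes each one.

Removing slivers with weights is an idea of Cheng, Dey, Edelsbrunner, Facello, and Teng~\cite{CDEFT}.
The local lemma was applied to Delaunay triangulations by Boissonnat, Dyer, and Ghosh~\cite{BDG}.
Breslin~\cite{Breslin} built thick triangulations of hyperbolic manifolds.
All three work with finite vertices.
Low-intensity hyperbolic Poisson--Voronoi tessellations were used, for another purpose, by Budzinski, Curien, and Petri~\cite{BCP}.
To connect our trees to a single geodesic we use an exchange argument in the style of Haxell~\cite{Haxell}; compare Aharoni and Berger~\cite{AB}.
Ge's theorem is not used.

\section{Background and tools}

\subsection{Conventions}

Fix $\eps=10^{-4}$ and a large integer $D$.
The constants implied by $O(\cdot)$ are absolute.
We write $X\lesssim Y$ to mean $X\le D^{O(1)}Y$.
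The constant $L$ is chosen last, and is large in terms of $D$.

Throughout, $N=\HH^3/\Gamma$ and $\gamma$ are as in Theorem~\ref{Thm:Main}.
Thus configurations of diameter $O(D)$ in $N$ lift isometrically to $\HH^3$, and we pass freely between the two.
Note that a shortest geodesic, of length $\ell$, does have a tube of radius $\ell/4$.
Indeed, an arc of length $d$ between distinct lifts gives an essential loop of length at most $d+\ell/2$.

Orient $\gamma$ in either direction.
Let $\cover\gamma\subset\HH^3$ be its full preimage, and let $V$ be the set of forward endpoints of its lifts.
We call the elements of $V$ \emph{labels}.

\subsection{Visual geometry}

Suppose that $x\in\HH^3$.
For an ideal point $v$, let $\xi_v(x)$ be the unit vector at $x$ pointing to $v$.
For a geodesic segment $s$ missing $x$, let $\xi_s(x)$ be the unit vector pointing to the nearest point of $s$.
These are the negative gradients of the Busemann function $b_v$ and of $d(\cdot,s)$.
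If $y$ lies at distance $t$ from $x$ in the direction $\zeta$, then
\begin{equation}\label{Eqn:Busemann}
e^{b_v(y)-b_v(x)}=\cosh t-\langle \zeta,\xi_v(x)\rangle\sinh t .
\end{equation}

For four vectors at $x$ define
\[
\Delta(\xi_0,\xi_1,\xi_2,\xi_3)=\det(\xi_1-\xi_0,\ \xi_2-\xi_0,\ \xi_3-\xi_0).
\]
For a quadruple $Q=(v_0,\dots,v_3)$ of ideal points, set
\[
\Delta_x(Q)=\Delta(\xi_{v_0}(x),\dots,\xi_{v_3}(x)).
\]
The Klein model centred at $x$ shows that the sign of $\Delta_x(Q)$ is the orientation of the ideal tetrahedron spanned by $Q$.
In the hyperboloid model, $\Delta_x(Q)$ is the determinant of four null vectors normalised at $x$.
Hence
\begin{equation}\label{Eqn:Basepoint}
|\Delta_y(Q)|\ge e^{-4d(x,y)}|\Delta_x(Q)| .
\end{equation}

A path in $\HH^3$ is \emph{nearly straight} if each subpath of length at most $D$ is longer than the distance between its endpoints by only $O(\log D)$.
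Cut a long nearly straight path into pieces of length between $D/4$ and $D/2$.
The chords of the pieces have length at least $D/5$ and meet at angles at least $D^{-O(1)}$.
So their perpendicular bisectors are nested and far apart.
This standard argument shows that a nearly straight path is within Hausdorff distance $O(\log D)$ of the geodesic with the same endpoints.
It also shows that the endpoints are distinct if the length is at least $D$.

\subsection{From Voronoi diagrams to triangulations}

Suppose that we are given finitely many geodesic segments in $N$, of length $O(D)$, whose union is $D$--dense.
Let $\calS$ be the set of their lifts.
Suppose that each $s\in\calS$ has a label $v(s)\in V$ and a Lipschitz function $h_s\colon\HH^3\to\RR$ with $|h_s-d(\cdot,s)|\le1$.
We require both to be $\Gamma$--equivariant.
Set $h=\min_s h_s$.

A \emph{vertex} is a point $x$, together with segments $s_0,\dots,s_3$ having distinct labels, such that $h_{s_i}(x)=h(x)$ for all $i$.
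Let $Q$ be its quadruple of labels.
The vertex is \emph{positive} if the $h_{s_i}$ are $C^1$ near $x$ and
\[
\Delta\big(-\nabla h_{s_0}(x),\dots,-\nabla h_{s_3}(x)\big)\cdot\Delta_x(Q)>0 .
\]

\begin{proposition}\label{Prop:Criterion}
Suppose that every vertex is positive.
Then $(N,\gamma)$ admits a positive spun triangulation, each tetrahedron of which is spanned by the labels of a vertex.
\end{proposition}

\begin{proof}
Add to each $h_s$ a small constant depending only on the orbit of $s$.
As $N$ is compact, each new vertex is close to an old vertex with the same four segments, and so is positive.
Segments that are minimal at a common point lie in distinct orbits, and a Lipschitz map from $\HH^3$ to $\RR^4$ has null image.
So for generic constants at most four segments are minimal at any point.

Let $K$ be the simplicial complex whose simplices are the finite subsets of $V$.
For small $\delta>0$, define an equivariant map $f\colon\HH^3\to K$ by giving the label $v(s)$ the weight $\max\{0,\delta+h(x)-h_s(x)\}$, summing over $s$, and normalising.
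The image lies in the three-skeleton.
The preimages of barycentres of three-simplices are exactly the vertices.
The local degree at a vertex is the sign of $\Delta(-\nabla h_{s_0},\dots,-\nabla h_{s_3})$.
Hence $f_*[N]$ is represented by a cycle $z$ of $K/\Gamma$ with one simplex for each orbit of vertices.
Every one of these simplices spans a positively oriented ideal tetrahedron.

The total volume of $z$ is $\Vol(N)$, by Thurston's spinning argument; compare~\cite{LTY}.
In detail, signed volume is an invariant cocycle on quadruples in $\HH^3\cup\partial\HH^3$.
Take a geodesic triangulation of $N$ and send the vertices of its lift equivariantly to $V$.
This gives a simplicial map to $K$ that is linearly homotopic to $f$.
By the cocycle identity, applied to prisms, moving the vertices does not change the total signed volume.

Now consider the ideal tetrahedra in $\HH^3$, one for each vertex.
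Their tips converge to $\cover\gamma$, so they form a locally finite family in $\HH^3-\cover\gamma$.
As $z$ is a cycle, any ideal triangle is a face of equally many tetrahedra on its two sides.
So the number of tetrahedra containing a generic point is constant.
Integrating over $N$ shows that this number is one.
Thus the interiors are disjoint, and every face has exactly one tetrahedron on each side.

It remains to check that the tetrahedra miss $\cover\gamma$.
Work in the upper half-space, with a lift of $\gamma$ running from $0$ to $\infty$ and stabilised by $w\mapsto\kappa w$.
The tetrahedra with a tip at $\infty$ project to Euclidean triangles with disjoint interiors.
These form finitely many $\kappa$--orbits, and at least one.
No triangle contains $0$, for it would then overlap its image under a power of $\kappa$ with small rotation angle.
Every side is shared by two triangles, so the triangles tile $\CC-\{0\}$.
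The tetrahedra above them therefore fill a neighbourhood of the axis, apart from the axis itself.
So no tetrahedron meets the axis.

The angles about each edge sum to $2\pi$, since the interiors are disjoint.
So the space glued from the tetrahedra maps to $\HH^3-\cover\gamma$ by a proper local isometry of degree one.
Its quotient by $\Gamma$ is the required triangulation of $N-\gamma$.
\end{proof}

\subsection{Two selection lemmas}

Fix radii $D_0,\dots,D_J$, with $J=O(D)$ and $D\le D_j=O(D)$.
Let $P_0,\dots,P_J$ be independent Poisson processes in $N$, where $P_j$ has intensity $D^2e^{-2D_j}$.
We call their points \emph{anchors}.
The expected number of points of $P_j$ in a ball of radius $D_j$ is comparable to $D^2$.
We compute expected numbers of tuples of distinct anchors with the Mecke formula~\cite[Theorem~4.4]{LP}: such an expectation is the integral against the product of the intensities.

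\begin{lemma}\label{Lem:Local}
Suppose that a measurable family of configurations, each of at most $16$ anchors, is declared forbidden.
Suppose that, for every $j$ and every ball $B$ of radius $D_j$, the expected number of forbidden configurations containing a point of $P_j\cap B$ is at most $10^{-3}$.
Then with positive probability no forbidden configuration occurs and, for all $j$, every ball of radius $D_j$ contains at least three points of $P_j$.
\end{lemma}

\begin{proof}
Cut $N$ into the Voronoi cells of a maximal $1/2$--separated set.
The restrictions of the $P_j$ to the cells are independent variables.
For each set of at most $16$ variables, consider the event that some forbidden configuration occupies exactly those variables.
For each cell centre $y$ and each $j$, consider also the event that $B(y,D_j-1)$ contains fewer than three points of $P_j$.
An event of the second kind has probability at most $e^{-cD^2}$, with $c>0$ absolute.

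Fix any one of these events.
The events of the first kind that share a variable with it have total probability at most $16\cdot10^{-3}$.
Only $e^{O(D)}$ events of the second kind share a variable with it.
So the total is less than $1/4$.
The Lov\'asz local lemma~\cite[Lemma~5.1.1]{AS}, with weights twice the probabilities, shows that with positive probability none of the events occurs.
\end{proof}

\begin{lemma}\label{Lem:Tree}
Suppose that the edges of a finite multigraph carry a reflexive, symmetric relation of \emph{conflict}, and that each edge conflicts with at most $\Lambda$ edges.
Suppose that every cut contains at least $4\Lambda$ edges.
Then there is a spanning tree in which no two distinct edges conflict.
\end{lemma}

\begin{proof}
Suppose not.
Consider conflict-free forests $T$ with the largest possible number of edges.
A \emph{chain} for $T$ is a sequence of edges $e_1,\dots,e_m$ with the following properties, where $Y_i$ denotes the set of edges of $T$ in conflict with $e_i$.
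\begin{itemize}
\item The edge $e_i$ joins distinct components of $T-(Y_1\cup\dots\cup Y_{i-1})$.
\item The edge $e_i$ conflicts with no earlier $e_l$ and with no edge of an earlier $Y_l$.
\end{itemize}
Suppose that all the $Y_i$ are nonempty, and let $k\ge m$ be the size of their union.
Deleting this union from $T$ leaves at least $k+2$ components.
At least $2\Lambda(k+2)$ edges run between these, and at most $2\Lambda k$ edges are excluded by conflicts.
So the chain can be extended.
Hence it can be extended until some $Y_m$ is empty for the first time; we then call it \emph{complete}.

Choose $T$ and a complete chain so that $(|Y_1|,\dots,|Y_m|)$ is lexicographically least.
As $T+e_m$ is conflict-free, it contains a cycle.
This cycle uses an edge $y$ of some $Y_i$; take $i$ least.
Set $T'=T-y+e_m$.
The cycle avoids $Y_1,\dots,Y_{i-1}$, so $e_1,\dots,e_i$ is a chain for $T'$.
Its conflict sets are $Y_1,\dots,Y_{i-1},Y_i-y$.
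Completing it contradicts our choice.
\end{proof}

\subsection{Slivers of random segments}

Suppose that $\mu$ is an isometry-invariant measure on geodesic segments of length $O(D)$ in $\HH^3$.
Its \emph{intensity} $\iota$ is the measure of the segments with midpoint in a set of unit volume.
The surface at distance $r$ from a segment has area $\lesssim e^{2r}$.
So, for fixed $x$, the pair $(d(x,s),\xi_s(x))$ has distribution
\begin{equation}\label{Eqn:Density}
m(r)\,dr\,d\xi, \qquad\text{where}\qquad m(r)\lesssim \iota\, e^{2r}
\end{equation}
and $d\xi$ is the uniform probability measure on the unit sphere.
Likewise, the segments within distance $r$ of a given segment of length $O(D)$ have measure $\lesssim\iota\,e^{2r}$.

\begin{definition}\label{Def:Bad}
A point $x$ is a \emph{sliver point} of segments $s_0,\dots,s_3$ if they are all at the same distance $r\in(0,D]$ from $x$, and the directions $\xi_i=\xi_{s_i}(x)$ satisfy
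\[
|\Delta(\xi_0,\dots,\xi_3)|<e^{\eps D-r}.
\]
A tuple $(s_0,\dots,s_{k-1})$, with $4\le k\le8$, is \emph{bad} if $s_0,\dots,s_3$ have a sliver point $x$ at which one of the following holds.
\begin{enumerate}
\item[(a)] We have $k=4$ and $r<(1-\eps)D$.
\item[(b)] We have $k=4$, and three of $\xi_0,\dots,\xi_3$ span a Euclidean triangle of area less than $e^{-12\eps D}$.
\item[(c)] We have $k>4$, there is no triangle as in (b), and every $s_i$ is within $(1+61\eps)D$ of $x$.
Furthermore, the directions of $s_4,\dots,s_{k-1}$ and of some $8-k$ of $s_0,\dots,s_3$ have $|\Delta|<e^{-D/2}$.
\end{enumerate}
We call $x$ a \emph{witness}.
\end{definition}

\begin{lemma}\label{Lem:Rare}
Suppose that $\mu$ has intensity $\lesssim e^{-2D}$.
Fix a segment $s$ of length $O(D)$, a number $k$, and a position in a $k$--tuple.
Then the $(k-1)$--tuples that become bad when $s$ is inserted at that position have $\mu^{k-1}$--measure $\lesssim e^{-\eps D}$.
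\end{lemma}

\begin{proof}
We begin with independent uniform points on the unit sphere.
Suppose that three of them span a triangle with sides $a,b,c$ and area $A$.
Its circumradius is at most one, so $A\ge abc/4$.
Any two of the sides are independent, and $\mathbb{E}[a^{-q}]$ is finite for $q<2$.
So H\"older's inequality gives
\[
\mathbb{E}\big[(abc)^{-5/4}\big]\le\mathbb{E}\big[(ab)^{-15/8}\big]<\infty .
\]
Hence $\mathbb{E}[A^{-1}]=O(1)$ and $\mathbb{E}[A^{-1}\mathbf{1}_{A<\alpha}]=O(\alpha^{1/4})$.
If two of the points are fixed, at distance $a$, then $A\ge a^2\min(b,c)/8$ and so $\mathbb{E}[A^{-1}]=O(a^{-2})$.
Finally, $|\Delta|$ is $2A$ times the distance of the fourth point from the plane of the triangle.
So by Archimedes' theorem, given the triangle,
\begin{equation}\label{Eqn:Archimedes}
\mathbb{P}\big(|\Delta|<\theta\big)\le\theta/A .
\end{equation}

Next, consider the map $x\mapsto\big(d(x,s_i)-d(x,s_0)\big)_{i=1,2,3}$.
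The absolute value of its Jacobian is $|\Delta(\xi_0,\dots,\xi_3)|$.
We apply the Kac--Rice formula (that is, the area formula; see~\cite[Chapter~6]{AW}).
With respect to $\mu^4$, the points equidistant from four segments have density
\[
m(r)^4\,|\Delta(\xi_0,\dots,\xi_3)|\;dr\,d\xi_0\cdots d\xi_3
\]
per unit volume.
By~\eqref{Eqn:Density} and~\eqref{Eqn:Archimedes}, the sliver points have density
\[
\lesssim e^{8r-8D}\,e^{2\eps D-2r}\,dr .
\]
The integral over $r\le D$ is $\lesssim e^{(-2+2\eps)D}$.

We can now bound the density $W$ of witnesses.
In case (a), restricting $r$ gains a factor $e^{-6\eps D}$.
In case (b), restricting the area gains a factor $O(e^{-3\eps D})$.
In case (c), each of the at most four further segments ranges over a set of measure $\lesssim e^{122\eps D}$, and has a uniform direction.
All triangles spanned by $\xi_0,\dots,\xi_3$ have area, and hence sides, at least $e^{-12\eps D}$.
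So by the first paragraph the last condition of (c) has probability $O(e^{24\eps D-D/2})$.
In every case $W\lesssim e^{(-2-\eps)D}$.

Finally, add to $\mu$ the invariant measure of intensity $e^{-2D}$ on the segments congruent to $s$.
The bound on $W$ still holds.
Let $\beta$ be the quantity to be estimated.
For each bad tuple, send a unit of mass from the midpoint of the segment in the given position to each witness.
As the isometry group is unimodular, the mass sent and the mass received per unit volume agree; see~\cite[Section~5]{BS}.
Thus $e^{-2D}\beta\le W$.
\end{proof}

\section{Spun triangulations when the systole is large}

In this section a \emph{graph in $N$} is a finite abstract graph, mapped to $N$ as a union of specified geodesic segments.
An end of one segment may be attached to an interior point of another.
Other intersections in $N$ play no role in the graph structure.
We write $\cover X$ for the pullback of a graph $X$ to $\HH^3$.

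Suppose that $X$ is connected and that its only cycle is $\gamma$.
Then each component of $\cover X$ is a tree containing exactly one lift of $\gamma$.
We denote by $X_v$ the component whose lift has forward endpoint $v$.

\begin{proposition}\label{Prop:Graph}
There is a connected graph $T$ in $N$, made of segments of length $O(D)$, with the following properties.
\begin{enumerate}
\item The only cycle of $T$ is $\gamma$.
\item The graph $T$ is $D$--dense.
\item Each $T_v$ is $O(\log D)$--quasiconvex, and distinct $T_v$ are disjoint in $\HH^3$.
\item No tuple of segments from pairwise distinct $T_v$ is bad.
\end{enumerate}
\end{proposition}

We build $T$ in two stages.
Lemma~\ref{Lem:Coarse} gives a connected graph at a coarse scale, and Lemma~\ref{Lem:Fine} gives the random branches to attach to it.
Set $\rho=1000D$.

\begin{lemma}\label{Lem:Coarse}
There is a connected $\rho$--dense graph $F$ in $N$, made of segments of length at most $2\rho$, with the following properties.
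\begin{enumerate}
\item The only cycle of $F$ is $\gamma$.
\item Distinct $F_v$ are at distance at least $\rho/5$.
\item A ball of radius $\rho/5$ meets $\lesssim1$ segments of $F$.
\item Reduced paths in $\cover F$ are nearly straight.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A disconnected graph.}
We use Lemma~\ref{Lem:Local} with a single process, of radius $D_0=\rho$.
Join two anchors by an edge whenever their distance is at most $\rho$.
Forbid
\begin{itemize}
\item edges shorter than $\rho/2$,
\item pairs of edges meeting at an anchor with angle less than $D^{-10}$, and
\item edges within $\rho/2$ of $\gamma$, or of an edge with which they share no anchor.
\end{itemize}
Fix a ball of radius $\rho$.
On average it contains $O(D^2)$ anchors, and each anchor has $O(D^2)$ edges, with independent uniform directions.
The edges have intensity $\lesssim e^{-2\rho}$, and at most one lift of $\gamma$ is within reach.
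So the three expected counts are $\lesssim e^{-\rho}$, then $O(D^{-14})$, then $\lesssim e^{-\rho}$.
Thus the lemma applies.

The resulting graph $G$ is $\rho$--dense.
Its degrees are at least two, and are $\lesssim1$ by the angle condition.
Its reduced paths are nearly straight.
So every component of $G$ contains an essential loop.
Let $G_0$ be the disjoint union of a maximal forest in $G$ with $\gamma$.
Here we cut $\gamma$ into segments of length between $\rho/2$ and $\rho$.
Distinct components of $\cover G_0$ are at distance at least $\rho/2$.
Also, no component of $G_0$ lies in a ball of radius $L/4$.

\emph{Bridges.}
A \emph{bridge} is a segment $[a,b]$ of length at most $2\rho$, joining distinct components of $G_0$, such that
\[
d(z,G_0)\ge\min\{d(z,a),d(z,b)\}-1\qquad\text{for all } z\in[a,b].
\]
Cut $N$ into cells as in the proof of Lemma~\ref{Lem:Local}.
For each cell and each pair of components, keep one bridge between them with midpoint in that cell, if there is one.
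Say that two bridges conflict if they come within $10\rho$ of each other.
The anchors are $\rho/2$--separated.
So each kept bridge conflicts with at most $\Lambda$ kept bridges, where $\Lambda$ depends only on $D$.

Split the components of $G_0$ into two nonempty classes, with unions $A$ and $B$.
We claim that at least $4\Lambda$ kept bridges join $A$ to $B$.
Let $Z$ be the set of points equidistant from $A$ and $B$.
A point of $Z$ is within $\rho$ of some $a\in A$ and some $b\in B$.
If $[a,b]$ is not a bridge, then some $c\in G_0$ and $z\in[a,b]$ violate the displayed inequality.
Replace $a$ or $b$ by $c$, according to the class of $c$.
This shortens the segment by at least one.
After at most $2\rho$ steps we reach a bridge.
So every point of $Z$ is within $10\rho^2$ of the midpoint of a kept bridge from $A$ to $B$.

If the claim fails, then $Z$ is covered by $4\Lambda$ closed balls of radius $10\rho^2$.
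Merging balls that meet, we cover $Z$ by disjoint balls of radius at most $40\Lambda\rho^2$.
We choose $L$ so that this radius is less than $L/4$.
Then the balls are embedded, and their complement is connected.
So $d(\cdot,A)-d(\cdot,B)$ has constant sign on the complement.
Hence one of $A$ and $B$ lies inside the balls, a contradiction.

By Lemma~\ref{Lem:Tree} there are bridges, no two within $10\rho$ of each other, that join the components of $G_0$ in the pattern of a tree.
Let $F$ be the union of $G_0$ with these bridges.

\emph{Verification.}
Property (1) is clear.
For (2), the only new case is a point of a bridge, at distance $t$ from the nearer end, and a point of $\cover G_0$ in another $F_v$.
Their distance is at least $\max\{t-1,\rho/2-t\}\ge\rho/5$.
For (3), any two edges of $G$ meeting the ball share an anchor.
The ball meets at most one bridge and $O(1)$ segments of $\gamma$.

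For (4), a reduced path of length at most $D$ contains at most one end of a bridge.
So we need only consider a path that runs from $z$ along a bridge to its end $a$, and then inside $\cover G_0$ to $y$.
The geodesic $[a,y]$ lies within $O(\log D)$ of $\cover G_0$.
Hence $d(z,[a,y])\ge d(z,a)-O(\log D)$.
As triangles are thin, $d(z,y)\ge d(z,a)+d(a,y)-O(\log D)$, as required.
\end{proof}

Fix such a graph $F$.
We now take new Poisson processes $P_0,\dots,P_J$, with radii $D_j=D+j$, where $D_J=20\rho$.
From here on, anchors are the points of these processes.

A \emph{twig} of level $j$ is a segment of length at most $D_{j+1}$ joining a point of $P_j$ to a point of $P_{j+1}$.
It is \emph{low} if $j<50D$ and \emph{high} otherwise.
The \emph{stalk} of a point of $P_J$ is a shortest segment from that point to $F$, chosen measurably.
Its length is at most $\rho$.
We call the stalks and the segments of $F$ \emph{special}.

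\begin{lemma}\label{Lem:Fine}
The sets $P_j$ can be chosen so that each $P_j$ is $D_j$--dense and none of the following occurs.
\begin{enumerate}
\item[(F1)] Two points of $P_J$ are within $10\rho$ of each other.
\item[(F2)] A high twig is within $3D$ of a special segment, and they share no anchor.
\item[(F3)] Some segments, no two sharing an anchor, form a bad tuple. Here either all are twigs, or one is special and the rest are low twigs.
\item[(F4)] A twig meets another twig or a special segment, and they share no anchor.
\end{enumerate}
\end{lemma}

\begin{proof}
We verify the hypothesis of Lemma~\ref{Lem:Local}.
Fix $j$ and a ball $B$ of radius $D_j$.
We estimate the expected number of forbidden configurations that contain a point $p\in P_j\cap B$.
On average there are $O(D^2)$ such points, each with $O(D^2)$ twigs.
The twigs of level $i$ have intensity $\lesssim e^{-2D_i}$.
So all twigs together have intensity $\lesssim e^{-2D}$, and the high twigs have intensity $\lesssim e^{-100D}$.

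Configurations of type (F4) have probability zero.
The count for (F1) is $\lesssim e^{20\rho-40\rho}$.

For (F3), first suppose that all the segments are twigs, or that the special segment is the stalk of $p$.
Apply Lemma~\ref{Lem:Rare} to the segment ending at $p$.
The count is $\lesssim e^{-\eps D}$.
Otherwise $p$ is an end of a low twig.
Then $D_j\le51D$, and the special segment passes within $105D<\rho/5$ of the centre of $B$.
On average there are $\lesssim1$ such special segments, by Lemma~\ref{Lem:Coarse}(3) and the intensity of $P_J$.
Applying Lemma~\ref{Lem:Rare} to each of them again gives $\lesssim e^{-\eps D}$.

For (F2), first suppose that the special segment is a stalk.
A given stalk has, on average, $\lesssim e^{6D-100D}$ high twigs within $3D$.
A given twig has, on average, $\lesssim e^{4\rho-40\rho}$ stalks within $3D$.
These bounds cover both positions of $p$.

It remains to count the high twigs at $p$ that come within $3D$ of $F$.
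Here $D_j\ge50D$.
Let $Y\subset\cover F$ consist of points at unit spacing along every segment.
A ball of radius $200D$ contains $\lesssim1$ points of $Y$.
A ball of radius $t$ is covered by $O(1+e^{2t-200D})$ such balls: cover the shell at radius $u\ge100D$ by caps of angular radius comparable to $e^{100D-u}$.
So
\[
|Y\cap B(x,t)|\lesssim1+e^{2t-200D}\qquad\text{for all $x$ and $t$.}
\]
It follows that the part of $B$ within $10D$ of $F$ has volume $\lesssim e^{2D_j-80D}$.
The anchors there contribute $\lesssim e^{-80D}$.
For any other $p$ we have $|Y\cap B(p,t)|\lesssim e^{2t-20D}$ for all $t$.
A ball of radius $3D+1$ centred at distance $t$ from $p$ has visual measure $O(e^{6D-2t})$.
Summing over the $O(D)$ relevant integers $t$, a twig at $p$ comes within $3D$ of $F$ with probability $\lesssim e^{-14D}$.

All of these counts tend to zero as $D$ grows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Graph}]
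Form $T$ from $F$ by adding all the stalks and, for each $p\in P_j$ with $j<J$, one twig from $p$ to $P_{j+1}$.
This attaches finite trees to $F$, so (1) holds.
Property (2) holds because $P_0$ is $D$--dense.

Two points of $T_v$ are joined in $T_v$ by $O(D)$ geodesic segments together with at most one reduced path in $F_v$.
That path is nearly straight.
In a geodesic polygon with $O(D)$ sides, each side lies within $O(\log D)$ of the union of the others.
So $T_v$ is $O(\log D)$--quasiconvex.

A point at distance $t$ along a stalk from its foot is at distance at least $\max\{t,\rho/5-t\}\ge100D$ from every other $F_v$.
Together with (F1), this shows that special segments in distinct $T_v$ are at least $100D$ apart.
Segments in distinct $T_v$ share no anchor.
So (F4) completes the proof of (3).

Finally, the segments of a bad tuple are within $3D$ of one another.
If they come from distinct $T_v$, then at most one is special.
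If one is, then the rest are low twigs by (F2).
So (F3) gives (4).
\end{proof}

Fix $T$.
Let $\calS$ be the set of segments of $\cover T$, and give each segment of $T_v$ the label $v$.
Set $H_v=d(\cdot,T_v)$.
By quasiconvexity, a geodesic between two points of $T_v$ stays at distance at least $H_v(x)-O(\log D)$ from $x$.
So $T_v\cup\{v\}$ has visual diameter $\lesssim e^{-H_v(x)}$ at $x$.
In particular,
\begin{equation}\label{Eqn:Visual}
|\xi_s(x)-\xi_v(x)|\lesssim e^{-H_v(x)}\qquad\text{for } s\subset T_v \text{ and } x\notin T_v .
\end{equation}

Consider a vertex $x$, with labels $Q$, for the functions $d(\cdot,s)$.
Its four segments are at a common distance $r\in(0,D]$.
We call $x$ a \emph{sliver vertex} if it is a sliver point of these segments.
By~\eqref{Eqn:Visual}, the determinant of their directions differs from $\Delta_x(Q)$ by $\lesssim e^{-r}$.
So any other vertex is positive and has $|\Delta_x(Q)|\ge e^{-D}$.

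The next lemma shows that sliver vertices are isolated and removable.
Set $\eta=e^{-3D/4}$.

\begin{lemma}\label{Lem:Sliver}
Suppose that $x$ is a sliver vertex with labels $Q=\{v_0,\dots,v_3\}$.
Then $|\Delta_x(Q)|\le e^{-0.99D}$, and the following hold for $y\in\HH^3$.
\begin{enumerate}
\item If $H_v(y)\le D+1$ for all $v\in Q$, then $d(x,y)<26\eps D$.
\item If $d(x,y)\le60\eps D$, then $|\xi_s(y)-\xi_{v(s)}(y)|\le e^{-0.99D}$ for all $s\in\calS$.
\item Suppose that $d(x,y)\le60\eps D$ and that $Q'\ne Q$ is a set of four labels, each with $H_v(y)\le D+1$. Then $|\Delta_y(Q')|\ge e^{-0.53D}$.
\item If $d(x,y)\le26\eps D$, then the numbers $H_{v_0}(y)+\eta$, $H_{v_1}(y)$, $H_{v_2}(y)$, and $H_{v_3}(y)$ are not all equal.
\end{enumerate}
\end{lemma}

\begin{proof}
The four segments at $x$ do not form a bad tuple.
So $r\ge(1-\eps)D$, which with~\eqref{Eqn:Visual} bounds $\Delta_x(Q)$.
Also, the triangles spanned by their directions have areas and sides at least $e^{-12\eps D}$.
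Set $t=d(x,y)$.

For (1), there is some $v\in Q$ such that every $z\in T_v$ makes an angle $\alpha\ge e^{-12\eps D}/3$ with $y$ at $x$.
The law of cosines gives
\[
\cosh d(y,z)\ge(1-\cos\alpha)\sinh t\,\sinh r .
\]
Thus $t\le25\eps D+O(1)$.

For (2), every label has $H_v(x)\ge r$, because $x$ is a vertex.
So $H_v(y)\ge(1-61\eps)D$, and we apply~\eqref{Eqn:Visual}.

For (3), extend the four segments at $x$ to a tuple by taking, for each label in $Q'-Q$, its segment nearest to $x$.
These are all within $(1+61\eps)D$ of $x$.
The tuple is not bad, so (2) gives $|\Delta_x(Q')|\ge e^{-D/2}/2$.
Now apply~\eqref{Eqn:Basepoint}, noting that $240\eps=0.024$.

For (4), let $b_i$ be the Busemann function of $v_i$ that vanishes at $x$.
By (2), the function $H_{v_i}-b_i$ is $e^{-0.99D}$--Lipschitz on the ball in question.
So $H_{v_i}(y)=r+b_i(y)+O(e^{-0.98D})$.
Suppose that the four numbers are equal, with common value $r+c$.
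Then, up to errors $O(e^{-0.98D})$, we have $b_0(y)=c-\eta$ and $b_i(y)=c$ for $i\ge1$.
In particular $c\ge-t-1$.

The bounds on $\Delta_x(Q)$ and on the areas give
\[
\xi_{v_0}(x)=\sum_{i=1}^3a_i\,\xi_{v_i}(x)+O(e^{-0.98D}),
\qquad \sum_{i=1}^3 a_i=1,\qquad a_i=O(e^{12\eps D}).
\]
By~\eqref{Eqn:Busemann},
\[
e^{b_0(y)}=\sum_{i=1}^3a_i\,e^{b_i(y)}+O(e^{t-0.98D}).
\]
Dividing by $e^c$ gives $e^{-\eta}=1+O(e^{-0.97D})$.
This is false for large $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
For each set $Q$ of four labels that has a sliver vertex, choose one such vertex $x_Q$ and one label $v_Q\in Q$.
We may do so equivariantly, since $Q$ has trivial stabiliser.
Let $B_Q$ be the closed ball of radius $27\eps D$ about $x_Q$.
If $Q'\ne Q$ and $d(x_Q,x_{Q'})\le60\eps D$, then Lemma~\ref{Lem:Sliver} gives
\[
e^{-0.53D}\le|\Delta_{x_{Q'}}(Q')|\le e^{-0.99D},
\]
which is absurd.
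So the balls $B_Q$ are disjoint.

Let $\chi_Q\colon\HH^3\to[0,1]$ be a smooth radial bump function supported in $B_Q$, with the same profile for all $Q$.
We require that $|\nabla\chi_Q|\le1$ and that $\chi_Q=1$ on $B(x_Q,26\eps D)$.
Define
\[
h_s=d(\cdot,s)+\eta\sum_{Q\,:\,v_Q=v(s)}\chi_Q .
\]

Suppose that $y$ is a vertex for these functions, with labels $Q'$.
Then $H_v(y)\le D+1$ for all $v\in Q'$.
There are two cases.

Suppose that $y$ lies in no $B_Q$.
Then nothing has changed near $y$.
It is not a sliver vertex, since otherwise Lemma~\ref{Lem:Sliver}(1) would place it in $B_{Q'}$.
So $y$ is positive.

Suppose instead that $y\in B_Q$.
Parts (1) and (4) of Lemma~\ref{Lem:Sliver} show that $Q'\ne Q$.
So $|\Delta_y(Q')|\ge e^{-0.53D}$ by part (3).
By part (2), each $-\nabla h_s(y)$ is within $2\eta=2e^{-0.75D}$ of $\xi_{v(s)}(y)$.
So $y$ is again positive.

Proposition~\ref{Prop:Criterion} now gives a positive spun triangulation of $(N,\gamma)$.
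Its tips lie at the forward endpoints for the chosen orientation of $\gamma$.
In both cases above, $|\Delta_y(Q')|\ge e^{-D}$.
The quadruples on the unit sphere with $|\Delta|\ge e^{-D}$ form a compact set, and none of them spans a flat tetrahedron.
So the dihedral angles have a positive lower bound $\theta_0$ depending only on $D$.
\end{proof}

\section{Further consequences and limits}\label{Sec:Further}

\subsection{Size and towers}

The angle bound controls the combinatorics of the triangulation.

\begin{corollary}
There is a universal constant $C$ such that the triangulation of Theorem~\ref{Thm:Main} has at most $C\Vol(N)$ tetrahedra, and every edge has degree at most $C$.
\end{corollary}

\begin{proof}
The degrees are at most $2\pi/\theta_0$.
The volumes of the tetrahedra are bounded below in terms of $\theta_0$, and they sum to $\Vol(N)$.
\end{proof}

The order of this bound is optimal, since ideal tetrahedra have bounded volume.

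\begin{corollary}
Suppose that $\HH^3/\Gamma$ is a closed oriented hyperbolic three-manifold.
Suppose that $\Gamma_1>\Gamma_2>\cdots$ are normal subgroups of finite index with trivial intersection.
Then, for all but finitely many $i$, the manifold $\HH^3/\Gamma_i$ has a positive spun triangulation about each of its shortest geodesics.
\end{corollary}

\begin{proof}
Only finitely many nontrivial conjugacy classes of $\Gamma$ have translation length less than $L$.
Each of them misses $\Gamma_i$ for large $i$.
\end{proof}

This applies to every such tower over \VolT.
It also applies to the towers of rational homology spheres of Calegari and Dunfield~\cite{CD, BE}.

\subsection{What remains open}

We have not computed $L$, and the value given by the proof would be enormous.
The argument needs large embedded balls at every point of $N$.
So it gives no information about \VolT\ itself, and the conjecture of~\cite{FPS} remains open.
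For the same reason it does not show that a wide tube about $\gamma$, with no hypothesis on the systole, is enough for a positive spun triangulation.

\end{document}
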